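\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{mainthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hJ}{\widehat{J}}
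\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\sign}{sign}

\title{The tree amplitude is the only local Yangian invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tree amplitudes of $\mathcal N=4$ super Yang--Mills theory are computed by the amplituhedron and are annihilated by a Yangian.
We prove a uniqueness statement that has been expected since this symmetry was found: for every number of particles and every helicity degree, the tree amplitude is, up to scale, the only rational Yangian invariant without spurious poles.
The proof rests on a correspondence between symmetry and real geometry, valid for all $m\geq 2$: every rational Yangian invariant is the canonical form of a unique weighted semi-algebraic set built from positroid cells.
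\end{abstract}

\section{Introduction}\label{sec:intro}

Arkani-Hamed and Trnka \cite{AT14} defined the \emph{amplituhedron} $\cA_{n,k,m}(Z)$ as the image of the totally non-negative Grassmannian under a positive linear map.
For $m=4$ its purpose is to produce the tree amplitudes of $\mathcal N=4$ super Yang--Mills theory without Feynman diagrams, as its \emph{canonical form} in the sense of \cite{ABL17}.
A canonical form is specified by the location of its poles and by its residues, which are prescribed recursively on all faces.
In physics the first condition is called locality and the second unitarity.
Koefler, Pavlov and Sinn \cite{KPS26} recently proved that these conditions have a unique solution for $m=2$ and generic $Z$.

An older proposal characterizes the amplitude without mentioning residues or faces.
Tree amplitudes are annihilated by the Yangian of $\mathfrak{sl}(4|4)$, the algebra generated by their superconformal and dual superconformal symmetries \cite{DHP09,DF10a}.
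This alone does not determine them, because every term of the BCFW recursion \cite{BCFW05} is invariant too.
The individual terms, however, have \emph{spurious} poles, whereas the amplitude has only the \emph{physical} poles $\br{i\,i{+}1\,j\,j{+}1}=0$.
It has been expected since 2009 that symmetry and the absence of spurious poles single out the amplitude.
The question goes back to \cite{KS09} and, in a closely related form, to \cite{BBG09}; see also \cite[\S4.2]{BBL11}.

\medskip

In this article we prove this statement for all $n$ and $k$.
It is a statement about complex differential equations, but the proof goes through positive geometry.
The variables are an $n\times m$ matrix $z$ and an $n\times m$ matrix $\chi$ with anticommuting entries.
A positroid variety $\Pi\subset\Gr(k,n)$ of dimension $km$, with canonical form $\omega_\Pi$, gives two functions.
The first is the Grassmannian residue
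\[
 F_\Pi=\int_\Pi \omega_\Pi\;\delta^{km}(Cz)\,\delta^{km}(C\chi)
\]
of \cite{ACCK10,MS09,ABC16}, a sum over the complex solutions $C\in\Pi$ of $Cz=0$.
The second is an integer-valued function $\mu_\Pi$ of a generic real matrix $z$.
It counts, with signs, the solutions in the positive part $\Pi_{>0}$.
Our first result says that the $F_\Pi$ exhaust the rational invariants, and that the two kinds of functions carry the same information.
Precise definitions are given in Sections~\ref{sec:prelim} and~\ref{sec:corr}.

\begin{mainthm}\label{thm:1}
Let $m\geq 2$. The rational Yangian invariants on $n$ points are exactly the linear combinations of the functions $F_\Pi$, where $k\geq 0$ and $\Pi\subset \Gr(k,n)$ is a positroid variety of dimension $km$.
For fixed $k$ and $F=\sum c_\Pi F_\Pi$, put $\mu_F=\sum c_\Pi\mu_\Pi$. Then the following hold.
\begin{enumerate}
\item The function $\mu_F$ depends only on $F$, and it determines $F$.
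\item The poles of $F$ are simple. They lie exactly on the irreducible hypersurfaces across which $\mu_F$ jumps.
\item The correspondence $F\mapsto\mu_F$ extends to invariants supported on subvarieties of any codimension, and it takes residues to boundaries.
\end{enumerate}
\end{mainthm}

Thus every rational Yangian invariant obeys the residue recursion of a canonical form, for a geometry with weights in the spirit of \cite{DHS23}.
The closest earlier results that we know of are the following.
\begin{itemize}
\item Korchemsky and Sokatchev \cite{KS09} treat $k=1$. They start from a linear combination of the known invariants and show that the cancellation of spurious poles fixes the relative coefficients.
\item Drummond and Ferro \cite{DF10b} and Korchemsky and Sokatchev \cite{KS10} show that the symmetry fixes the measure in the Grassmannian integral. This presupposes an integral representation, and it does not say which contours give rational functions.
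\item The classification of invariants in \cite{ABC16} is a classification of positroid residues, and builds on the previous item. Not every invariant is of this kind: there are elliptic ones \cite{BKL21}.
\end{itemize}

For $m=2$ and $m=4$ the amplituhedron is tiled by images of positroid cells \cite{BH19,PSW23,ELT25}.
Let $R_{n,k}$ be the sum of the $F_\Pi$ over the tiles, oriented coherently.
For $m=4$ this is the BCFW formula for the N$^k$MHV tree superamplitude divided by the MHV one.
Our main result is the following.

\begin{mainthm}\label{thm:2}
Let $m\in\{2,4\}$ and $n\geq m$. The rational Yangian invariants on $n$ points with only physical poles are exactly the linear combinations of $R_{n,0},\dots,R_{n,n-m}$.
\end{mainthm}

Nothing is assumed about the orders of the poles, the residues, collinear limits, or the behavior at infinity.
In particular, tree-level unitarity follows from symmetry and locality, up to one normalization constant for each $(n,k)$.
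We prove a stronger uniqueness statement for every $m\geq2$: up to scale, at most one rational invariant of degree $km$ has no pole on the open amplituhedron (Theorem~\ref{thm:unique}).

\medskip

The proof has three steps.
First, we enlarge the problem to invariants supported on subvarieties, so that residues of invariants are again invariants.
The top coefficient of the monodromy matrix is a product of first order operators, and this forces the support of an invariant to be preserved by a BCFW shift, unless a point can be removed.
Second, we show that the level one generators control the behavior under large shifts.
Partial fractions then rebuild any invariant from its residues and from an invariant on fewer points.
Third, real semi-algebraic chains satisfy the same recursion, with boundaries in place of residues.
Comparing the two recursions gives Theorem~\ref{thm:1}.
Theorem~\ref{thm:2} then comes down to the connectedness of the amplituhedron.
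The use of BCFW shifts to \emph{construct} invariants comes from \cite{ABC11,ABC16}, and the monodromy matrix was brought into the subject in \cite{CDK14,FKKS14}.
Here we use these tools in the opposite direction, to take an arbitrary invariant apart.

Section~\ref{sec:prelim} fixes notation and collects known facts.
Section~\ref{sec:support} contains the first two steps.
Theorem~\ref{thm:1} is proved in Section~\ref{sec:corr}, and Theorem~\ref{thm:2} in Section~\ref{sec:last}.

\section{Preliminaries}\label{sec:prelim}

This section introduces Yangian invariants, positroid varieties, and the amplituhedron in the coordinates that we use.
Throughout, $m\geq2$ is fixed.

\medskip

Let $V_n$ be the space of complex $n\times m$ matrices $z$, with rows $z_1,\dots,z_n$ and maximal minors $\br{i_1\cdots i_m}$.
For $S\subset[n]$ let $V_S\subset V_n$ be the subspace where the rows indexed by $S$ vanish.
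Let $\Lambda_n$ be the exterior algebra on the entries of an $n\times m$ matrix $\chi$, and put $\cZ=(z\,|\,\chi)$.
Capital indices run over all $2m$ columns of $\cZ$, and $|A|\in\{0,1\}$ is the parity of column $A$.
The indices $a,b$ run over the $m$ even columns.
Let $\cD_n$ be the algebra generated by the entries $\cZ_i^A$ and the derivatives $\partial_{iA}=\partial/\partial\cZ_i^A$.
The operators $E_{ij}=\sum_A\cZ_i^A\partial_{jA}$ satisfy the relations of $\mathfrak{gl}_n$, and
\begin{equation}\label{eq:comm}
 [E_{ij},\cZ_l^A]=\delta_{jl}\cZ_i^A,\qquad [E_{ij},\partial_{lA}]=-\delta_{il}\partial_{jA}.
\end{equation}
The Yangian generators of level zero and one are \cite[(23), (24)]{DF10b}
\[
 J^A_B=\sum_i\cZ_i^A\partial_{iB},\qquad
 \hJ^A_B=\sum_{i<j}\bigl(\cZ_i^AE_{ji}\partial_{jB}-\cZ_j^AE_{ij}\partial_{iB}\bigr).
\]

\begin{definition}[Yangian invariants]\label{def:inv}
An element $F$ of a $\cD_n$-module is a \emph{Yangian invariant}, or just an \emph{invariant}, if
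\[
 E_{ii}F=0\ \text{ for all } i,\qquad J^A_BF=\hJ^A_BF=0\ \text{ for all } A\neq B.
\]
A \emph{rational} invariant on $n$ points is an invariant in $\C(z)\otimes\Lambda_n$.
By \emph{degree} we always mean the degree in $\chi$.
\end{definition}

The diagonal generators of supertrace zero are commutators of the ones above, so this is the usual notion.
The homogeneous components of a rational invariant are invariants.

\begin{definition}[Locality]
Let $m$ be even. A minor $\br{S}$ is \emph{physical} if $S$ is a disjoint union of $m/2$ pairs $\{i,i+1\}$, with indices modulo $n$.
A rational invariant is \emph{local} if each of its irreducible polar hypersurfaces is the zero set of a physical minor.
\end{definition}

We turn to positroid varieties $\Pi\subset\Gr(k,n)$ and their cells $\Pi_{>0}\subset\Gr(k,n)_{\geq0}$ \cite{Pos06,KLS13}.
They are indexed by \emph{bounded affine permutations}.
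These are the bijections $f$ of $\mathbb Z$ with $f(j+n)=f(j)+n$, $j\leq f(j)\leq j+n$ and $\sum_{j=1}^n(f(j)-j)=kn$.
The variety $\Pi_f$ has a \emph{loop} at $j$ if $f(j)=j$, which means that column $j$ of every $C\in\Pi_f$ vanishes.
It has a \emph{coloop} at $j$ if $f(j)=j+n$, which means that every $C\in\Pi_f$ contains the basis vector $e_j$.
We write $\Ch_d(k,n)$ for the space of cellular $d$-chains of $\Gr(k,n)_{\geq0}$ with complex coefficients, and $\partial$ for the boundary map.
Boundaries are oriented with the inward normal first.
The letter $\Pi$ also stands for the cell $\Pi_{>0}$ with a chosen orientation.

For $1\leq i<n$ let $x_i(t)\in\GL_n$ be the identity matrix with an additional entry $t$ in position $(i,i+1)$.
It acts on $\Gr(k,n)$ from the right.
It acts on $\cZ$ from the left by the \emph{shift} $\cZ_i\mapsto\cZ_i+t\cZ_{i+1}$, whose generator is $E_{i+1,i}$.
A subvariety of $\Gr(k,n)$ or of $V_n$ is \emph{$i$-stable} if it is preserved by all $x_i(t)$.
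The following facts are known; see \cite{Pos06,KLS13,KLS14,GKL22} and the account in \cite[Sections 7 and 13]{Lam16}.

\begin{proposition}\label{prop:positroid}
Let $\Pi=\Pi_f$ be a positroid variety.
\begin{enumerate}
\item $\Pi$ is normal. It has a real rational top form $\omega_\Pi$, its canonical form, which is invariant under rescaling of columns and orients $\Pi_{>0}$. The poles of $\omega_\Pi$ are simple and lie along the facets of $\Pi$. The residues are the canonical forms of the facets with their boundary orientations.
\item Deleting column $j$ identifies the positroid varieties with a loop at $j$ with those of $\Gr(k,n-1)$. Let $\sigma_j$ change the signs of all coordinates after $j$. Then $C=\C e_j\oplus C'\sigma_j$ identifies the positroid varieties with a coloop at $j$ with those of $\Gr(k-1,n-1)$. Both identifications preserve cells and canonical forms.
\item $\Pi$ is $i$-stable if and only if $f(i)<f(i+1)$. If it is not, let $\Pi^+$ be the positroid variety obtained by exchanging $f(i)$ and $f(i+1)$. Then $(t,C)\mapsto Cx_i(t)$ is a birational map $\A^1\times\Pi\to\Pi^+$. It restricts to a homeomorphism $\R_{>0}\times\Pi_{>0}\to\Pi^+_{>0}$, and $\omega_{\Pi^+}=\frac{dt}{t}\wedge\omega_\Pi$ for one orientation of $\Pi^+$.
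\end{enumerate}
\end{proposition}

We always give $\Pi^+$ this orientation, and we extend $\Pi\mapsto\Pi^+$ linearly to chains of cells that are not $i$-stable.

\begin{corollary}\label{cor:bridge}
\begin{enumerate}
\item If $\Pi$ is not $i$-stable, then $\partial\Pi^+-\Pi$ is a combination of $i$-stable cells.
\item An $i$-stable positroid variety is of the form $\Pi^+$, or has a loop at $i$, or has a coloop at $i+1$.
\item If $n\geq2$, a positroid variety without coloops is $i$-stable for some $i$.
\end{enumerate}
\end{corollary}
\begin{proof}
A facet $\Pi'$ of $\Pi^+$ that is not $i$-stable satisfies $(\Pi')^+=\Pi^+$, and hence equals $\Pi$. This gives~1.
If $i<f(i)<f(i+1)<i+1+n$, then exchanging $f(i)$ and $f(i+1)$ yields a bounded affine permutation. This gives~2.
Finally, $f(1)>\dots>f(n)\geq n$ forces $f(1)=n+1$, which gives~3.
\end{proof}

\begin{definition}[Amplituhedron]
Let $k+m\leq n$. A real $n\times(k+m)$ matrix $Z$ is \emph{positive} if all its maximal minors are positive.
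In this case $CZ$ has rank $k$ for every $C\in\Gr(k,n)_{\geq0}$, and the \emph{amplituhedron} is
$\cA_{n,k,m}(Z)=\{CZ\mid C\in\Gr(k,n)_{\geq0}\}\subset\Gr(k,k+m)$.
\end{definition}

Following \cite{ATT18}, we treat all $Z$ at once by passing to $V_n(\R)$.
Let $\cP$ be the set of all products $z=Zy$, where $Z$ is positive and $y$ is a real $(k+m)\times m$ matrix of rank $m$. Put
\begin{align*}
 \cA&=\{z\in\cP\mid Cz=0\text{ for some }C\in\Gr(k,n)_{\geq0}\},\\
 \cU&=\{z\in\cP\mid Cz=0\text{ for some }C\in\Gr(k,n)_{>0}\}.
\end{align*}
For $C\in\Gr(k,n)_{\geq0}$ the equation $CZy=0$ says that $CZ$ is the point $y^\perp\in\Gr(k,k+m)$.
Hence $Zy\in\cA$ if and only if $y^\perp\in\cA_{n,k,m}(Z)$, and the minors of $Zy$ are the twistor coordinates of $y^\perp$.
We call $\cU$ the \emph{open amplituhedron}.

For a positroid variety $\Pi$, let $B_\Pi$ be the set of triples $(C,Z,y)$ with $C\in\Pi_{>0}$, with $Z$ and $y$ as above, and with $CZy=0$.
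The pairs $(C,Z)$ form a connected manifold, and $B_\Pi$ is a principal $\GL_m(\R)$-bundle over it.
So $\GL_m(\R)$ permutes the connected components of $B_\Pi$ transitively.
The same then holds for $\cU$, which is the image of $B_{\Gr(k,n)}$.

\begin{lemma}\label{lem:ampl}
\begin{enumerate}
\item The map $(Z,y)\mapsto Zy$ is open. Its image $\cP$ meets $V_S$ for every $k$-element set $S$.
\item $\cU$ is open and $\cA$ is closed in $\cP$. If $Zy\in\cA$, then $Zy'\in\cU$ for some $y'$ arbitrarily close to $y$. In particular, $\dim(\cA\setminus\cU)<nm$.
\item Let $\br{S}$ be $\br{1\cdots m}$ or a physical minor. As a function of $Zy$, it does not take both signs on any connected component of $B_\Pi$. It has no zeros on $\cU$.
\end{enumerate}
\end{lemma}
\begin{proof}
For fixed $y$ the map $Z\mapsto Zy$ is linear and surjective, so it is open.
Choosing for $y$ a basis of the kernel of the submatrix $Z_S$ gives a point of $V_S$. This proves~1.

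If $z$ has rank $m$ and $Cz=0$, then every matrix near $z$ is annihilated by a point near $C$. So $\cU$ is open.
The set $\cA$ is closed in $\cP$ because $\Gr(k,n)_{\geq0}$ is compact.
To find $y'$, move $C$ into $\Gr(k,n)_{>0}$ and let a basis of $\ker CZ$ move with it.
The frontier of a semi-algebraic set has smaller dimension than the set, and 2 follows.

For 3, represent $C$ by its reduced echelon form, which has non-negative minors.
The minors of $Zy$ are proportional to the determinants
\[
 \det\begin{pmatrix}CZ\\ Z_S\end{pmatrix}=\sum_{T\cap S=\varnothing}\pm\det(C_T)\det(Z_{T\cup S}),
\]
with a non-zero factor that is continuous on $B_\Pi$.
The sign of a term is the parity of the number of pairs $(t,s)\in T\times S$ with $t>s$.
For the sets $S$ in question this parity does not depend on $T$.
\end{proof}

\section{Yangian invariants supported on subvarieties}\label{sec:support}

The residue of a rational invariant along a pole is a delta function on a hypersurface.
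To argue by induction we therefore need invariants of this kind in every codimension.
In this section we show how they can be reduced to fewer points or to smaller supports.
Positroids play no role here.

\subsection{Residues}

Let $Y$ be an irreducible closed subvariety of codimension $c$ in a smooth variety.
Let $\cO$ be the local ring of the ambient variety along $Y$, and let $h_1,\dots,h_c$ generate its maximal ideal $\fm$.
The local cohomology module
\[
 H_Y=\cO\bigl[(h_1\cdots h_c)^{-1}\bigr]\Big/\sum_j\cO\bigl[(h_1\cdots\widehat{h_j}\cdots h_c)^{-1}\bigr]
\]
consists of the delta function of $Y$ and its derivatives, with rational coefficients.
Each element is killed by a power of $\fm$, and functions that do not vanish identically on $Y$ act invertibly.
For every prime divisor $Y'\subset Y$ there is a map $\Res_{Y'}\colon H_Y\to H_{Y'}$, and each element has only finitely many non-zero residues.
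These maps are the differentials of the Cousin complex \cite[Chapter IV]{Har66}.
They commute with differential operators, since local cohomology is functorial for maps of sheaves of abelian groups.
For $c=0$ the module $H_Y$ is the function field, and $\Res_{Y'}$ is the full polar part along $Y'$.

We need these objects explicitly for a product $Y=Y_0\times\A^r\subset U_0\times\A^r$, with coordinates $s$ on $\A^r$.
Choose a copy of $K_0=\C(Y_0)$ in the completed local ring of $U_0$ along $Y_0$.
The module $H_Y$ arises from $H_{Y_0}[s]$ by inverting the polynomials that are non-zero on $Y$.
Each of them acts as its restriction to $Y$, an element of $K_0[s]$, plus a commuting locally nilpotent operator. Hence
\begin{equation}\label{eq:product}
 H_Y=H_{Y_0}\otimes_{K_0}K_0(s).
\end{equation}
If $r=1$ and $Y'$ is defined by an irreducible $g\in K_0[s]$, then $\Res_{Y'}$ is, up to sign, the projection to $H_{Y_0}\otimes_{K_0}\bigl(K_0(s)/K_0[s]_{(g)}\bigr)$.

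For $Y\subset V_n$ we put $M_Y=H_Y\otimes\Lambda_n$.
This is a $\cD_n$-module, and all residues of an invariant in $M_Y$ are invariants.
The invariants in $M_{V_n}$ are the rational ones.

\begin{lemma}\label{lem:injective}
Let $\xi$ be the sum of a polynomial vector field $v$ on $V_n$ and an endomorphism of $\Lambda_n$.
If $v$ is not tangent to $Y$, then $\xi$ is injective on $M_Y$.
\end{lemma}
\begin{proof}
Choose $h\in\fm$ such that $v(h)$ is a unit. Suppose that $F\neq0$ and $\xi F=0$, and let $p\geq1$ be minimal with $h^pF=0$.
Then $0=\xi(h^pF)=p\,v(h)h^{p-1}F$, a contradiction.
\end{proof}

\begin{remark}\label{rem:SL}
If $M_Y$ contains a non-zero invariant, then the lemma applied to the $J^a_b$ shows that $Y$ is preserved by $\SL_m$.
So for each $j$, either $z_j$ vanishes on $Y$, or every entry $z_j^a$ acts invertibly on $M_Y$.
\end{remark}

There are two ways of removing a point $j$. We write $V_{n-1}$ for the space of matrices without row $j$, and
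\[
 \delta(\cZ_j)=\frac{\chi_j^1\cdots\chi_j^m}{z_j^1\cdots z_j^m}
\]
for the delta function at $\cZ_j=0$, viewed as a local cohomology class.

\begin{lemma}\label{lem:remove}
Let $F\in M_Y$ be a non-zero invariant.
\begin{enumerate}
\item If $\partial_{jb}F=0$ for all $b$, then $Y=Y'\times\C^m$ with $Y'\subset V_{n-1}$, and $F=F'$ for an invariant $F'\in M_{Y'}$.
\item If $z_j$ vanishes on $Y$, so that $Y=Y'\times\{0\}$, then $F=\delta(\cZ_j)F'$ for an invariant $F'\in M_{Y'}$.
\end{enumerate}
Conversely, both formulas turn invariants on $n-1$ points into invariants on $n$ points.
\end{lemma}
\begin{proof}
In case 1, $Y$ is a product by Lemma~\ref{lem:injective}, and $F$ is independent of $z_j$ by \eqref{eq:product}.
The equation $E_{jj}F=0$ then says that $F$ is independent of $\chi_j$.
On an element independent of $\cZ_j$, every term of $J^A_B$ or $\hJ^A_B$ that involves the index $j$ vanishes.

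In case 2, $M_Y$ is the direct sum of copies of $M_{Y'}$ indexed by the monomials in $\cZ_j$ in which every $z_j^a$ has a negative exponent.
The operator $E_{jj}$ acts by the total degree of the monomial.
There are only $m$ odd variables $\chi_j$, so this degree is zero only for $\delta(\cZ_j)$. Hence $F=\delta(\cZ_j)F'$.
An element $F$ of this form is killed by all $\cZ_j^A$.
So $\cZ_j^A\partial_{jB}F=0$ for $A\neq B$, and \eqref{eq:comm} gives
\[
 \cZ_i^AE_{ji}\partial_{jB}F=-\cZ_i^A\partial_{iB}F=\cZ_j^AE_{ij}\partial_{iB}F\qquad(i\neq j).
\]
Thus the terms of $\hJ^A_BF$ that involve $j$ cancel in pairs.
In both cases $F$ is therefore an invariant if and only if $F'$ is.
\end{proof}

\subsection{The support is preserved by a shift}

The operators in Definition~\ref{def:inv} are sums of many terms.
They have a consequence that consists of a single product.

\begin{proposition}\label{prop:top}
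Let $n\geq1$. Every invariant $F$ satisfies
\[
 z_1^a\,E_{21}E_{32}\cdots E_{n,n-1}\,\partial_{nb}\,F=0\qquad\text{for all }a\neq b.
\]
\end{proposition}
\begin{proof}
Put $t^{(0)}_{ab}=\delta_{ab}$ and, for $r\geq 1$,
\[
 t^{(r)}_{ab}=\sum_{i_1<\dots<i_r}z_{i_1}^aE_{i_2i_1}\cdots E_{i_ri_{r-1}}\partial_{i_rb}.
\]
Then $\sum_rt^{(r)}_{ab}u^{-r}$ is the even block of the monodromy matrix $L_1(u)\cdots L_n(u)$, where $L_i(u)_{AB}=\delta_{AB}+(-1)^{|A|}\cZ_i^A\partial_{iB}/u$.
This product satisfies the defining relations of the Yangian of $\mathfrak{gl}(m|m)$, by the evaluation homomorphism and the coproduct \cite{Gow07}.
For even indices $a,b,c,d$ these relations read
\begin{equation}\label{eq:RTT}
 [t^{(r+1)}_{cd},t^{(p)}_{ab}]-[t^{(r)}_{cd},t^{(p+1)}_{ab}]=t^{(r)}_{ad}t^{(p)}_{cb}-t^{(p)}_{ad}t^{(r)}_{cb}.
\end{equation}
We show that $t^{(p)}_{ab}F=0$ for all $a\neq b$ and $p\geq1$. The case $p=n$ is the claim.

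We have $t^{(1)}_{ab}=J^a_b$. Since there are equally many even and odd columns, we also have $\sum_C(-1)^{|C|}\partial_{iC}\cZ_j^C=E_{ji}$ for all $i,j$. Therefore
\[
 2t^{(2)}_{ab}=\hJ^a_b+\sum_C(-1)^{|C|}J^a_CJ^C_b+J^a_b-\sum_iz_i^a\partial_{ib}E_{ii}.
\]
Every term on the right kills $F$; for $C=b$ use $J^a_bJ^b_b=(J^b_b+1)J^a_b$.
So $t^{(2)}_{ab}F=0$, and $F$ is also killed by $h=[t^{(1)}_{ab},t^{(2)}_{ba}]=t^{(2)}_{aa}-t^{(2)}_{bb}$.
The cases $r=0$ and $r=1$ of \eqref{eq:RTT} give
\begin{align*}
 [t^{(2)}_{aa},t^{(p)}_{ab}]&=t^{(p+1)}_{ab}+t^{(1)}_{aa}t^{(p)}_{ab}-t^{(p)}_{aa}t^{(1)}_{ab},\\
 [t^{(2)}_{bb},t^{(p)}_{ab}]&=-t^{(p+1)}_{ab}-t^{(1)}_{bb}t^{(p)}_{ab}+t^{(p)}_{bb}t^{(1)}_{ab}.
\end{align*}
If $t^{(p)}_{ab}F=0$, then the difference of these identities yields $2t^{(p+1)}_{ab}F=[h,t^{(p)}_{ab}]F=0$.
\end{proof}

\begin{corollary}\label{cor:support}
Let $n\geq1$ and let $F\in M_Y$ be a non-zero invariant.
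Then some row $z_j$ vanishes on $Y$, or $\partial_{nb}F=0$ for all $b$, or $Y$ is $i$-stable for some $i$.
\end{corollary}
\begin{proof}
Suppose that the first and third alternatives fail.
Then $z_1^a$ and all $E_{i+1,i}$ are injective on $M_Y$, by Remark~\ref{rem:SL} and Lemma~\ref{lem:injective}.
Since $m\geq2$, Proposition~\ref{prop:top} gives $\partial_{nb}F=0$ for every $b$.
\end{proof}

\subsection{Large shifts}\label{sec:shifts}

In this subsection $Y$ is $i$-stable and $z_{i+1}$ does not vanish on $Y$. We write $E=E_{i+1,i}$.
A prime divisor of $Y$ is \emph{horizontal} if it is not $i$-stable.

Choose an entry $z^a_{i+1}$ that does not vanish on $Y$, and put $s=z_i^a/z_{i+1}^a$.
The shift identifies the open set $\{z^a_{i+1}\neq0\}$ with $U_0\times\A^1$, where $U_0$ is the locus $s=0$.
The variety $Y$ meets it in a product $Y_0\times\A^1$.
We also replace the odd coordinates $\chi_i$ by $\chi_i-s\chi_{i+1}$.
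In the new coordinates the shift is $s\mapsto s+t$, and $E=\partial/\partial s$.
By \eqref{eq:product},
\[
 M_Y=N\otimes_{K_0}K_0(s),
\]
where $N$ is the tensor product of $H_{Y_0}$ with the exterior algebra on the new odd coordinates.
The divisors of $Y$ inside $\{z_{i+1}^a=0\}$ are $i$-stable, so the horizontal divisors correspond to the irreducible polynomials in $K_0[s]$.
Hence $F\in M_Y$ has no horizontal residues if and only if it is a polynomial in $s$.
We say that $F$ \emph{decays} if its partial fraction decomposition in $s$ has no polynomial part. Thus
\begin{equation}\label{eq:liouville}
 \text{a decaying element without horizontal residues is zero.}
\end{equation}

\begin{proposition}\label{prop:shift}
\begin{enumerate}
\item If $F\in M_Y$ is an invariant without horizontal residues, then $\partial_{ib}F=0$ for all $b$.
\item If $F\in M_Y$ decays and its horizontal residues are invariants, then $F$ is an invariant.
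\end{enumerate}
\end{proposition}
\begin{proof}
To shorten the formulas we write $1,2$ for the indices $i,i+1$.
Replace $s$ by $s+t$ in $F$ and expand at $t=\infty$.
This gives a series $F(t)=\sum_{r\leq p}F_rt^r$ with coefficients in $M_Y$, and $F$ decays if and only if we can take $p=-1$.
For $D\in\cD_n$ we have
\[
 EF(t)=\tfrac{d}{dt}F(t),\qquad (DF)(t)=\bigl(e^{t\operatorname{ad}E}D\bigr)F(t).
\]
These identities are clear for polynomials in $s$, and they pass to fractions by the quotient rule.

The operator $E$ commutes with $J^A_B$ and with $E_{jj}$ for $j\neq1,2$. Moreover,
\begin{equation}\label{eq:weights}
 (E_{11}F)(t)=\sum_r(E_{11}+r)F_r\,t^r,\qquad (E_{22}F)(t)=\sum_r(E_{22}-r)F_r\,t^r.
\end{equation}
Since the indices $1,2$ are adjacent, for $j\neq1,2$ the terms of $\hJ^A_B$ that couple $j$ to $1$ or $2$ add up to
$\pm\sum_{l=1,2}(\cZ_l^AE_{jl}\partial_{jB}-\cZ_j^AE_{lj}\partial_{lB})$.
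By \eqref{eq:comm} this sum commutes with $E$.
So only the term $\cZ_1^AE_{21}\partial_{2B}-\cZ_2^AE_{12}\partial_{1B}$ contributes to $[E,\hJ^A_B]$, and \eqref{eq:comm} gives
\begin{gather*}
 [E,\hJ^A_B]=(\cZ_2^A\partial_{2B}-\cZ_1^A\partial_{1B})E-\cZ_2^A\partial_{1B}(E_{22}-E_{11}+2),\\
 [E,[E,\hJ^A_B]]=0.
\end{gather*}
Suppose now that $E_{11}F=E_{22}F=0$. Then $(E_{22}-E_{11})F_p=2pF_p$ by \eqref{eq:weights}, and $EF_p=0$. Hence
\begin{equation}\label{eq:indicial}
 (\hJ^A_BF)(t)=-2(p+1)\,\cZ_2^A\partial_{1B}F_p\;t^{p+1}+O(t^p).
\end{equation}

We prove 1. We may assume $F\neq0$.
Then $F(t)$ is a polynomial of some degree $p\geq0$, with $F_0=F$.
By \eqref{eq:indicial} and Remark~\ref{rem:SL}, we have $\partial_{1b}F_p=0$ for all $b$.
So $E_{11}$ acts on $F_p$ by counting the variables $\chi_1$, and this counting operator has no negative eigenvalue.
But $E_{11}F_p=-pF_p$ by \eqref{eq:weights}. Hence $p=0$ and $F=F_p$.

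We prove 2. For each operator $D$ in Definition~\ref{def:inv}, the element $DF$ has no horizontal residues.
If $D$ is $J^A_B$ or $E_{jj}$, then $DF$ decays by the formulas above, so it vanishes by \eqref{eq:liouville}.
Now \eqref{eq:indicial} applies with $p=-1$.
Its leading term vanishes, so $\hJ^A_BF$ decays and is zero as well.
\end{proof}

\section{Yangian invariants are canonical forms}\label{sec:corr}

In this section we attach to each positroid cell, of any dimension, an invariant and a real chain.
We show that all invariants arise in this way, and that the two constructions satisfy the same linear relations.

\subsection{Forms and chains from positroid cells}

We use two standard pushforward operations, one complex and one real.

Multiplying by the standard volume form $dz$ and taking the Poincar\'e residue identifies the elements of $H_Y$ killed by $\fm$ with the rational top forms on $Y$.
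If $Y$ is normal and such a form has at most a simple pole along $Y'$, then $\Res_{Y'}$ is its Poincar\'e residue.
We normalize signs so that $\frac{dh}{h}\wedge\eta$ has residue $\eta|_{h=0}$.
For a proper map $q$ of smooth varieties, Grothendieck's residue theorem \cite[Chapter VII, Theorem 2.1]{Har66} says that the trace $q_*$ is a map between the Cousin complexes of the canonical sheaves, that is, it commutes with residues.
The trace of a top form on a subvariety $W$ is the sum over the branches of $W\to q(W)$ if $\dim q(W)=\dim W$, and it is zero otherwise.
See also \cite{GR15} for an account in terms of logarithmic forms.

A \emph{semi-algebraic $e$-chain} is a finite complex linear combination of oriented $e$-dimensional semi-algebraic manifolds, not necessarily bounded.
Two chains are equal if their multiplicities agree outside a set of smaller dimension.
The multiplicity of a pushforward at a generic point is the signed sum of the multiplicities at its preimages, and pieces whose image has smaller dimension are dropped.
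The boundary operator commutes with proper pushforward and with restriction to open sets \cite[\S9.2]{KaS90}.
An $e$-chain in $V_n(\R)$ is uniquely a sum of \emph{components}, supported on distinct irreducible $e$-dimensional subvarieties of $V_n$.

\medskip

Now let $I=\{(C,z)\in\Gr(k,n)\times V_n\mid Cz=0\}$.
It is a vector bundle of rank $m(n-k)$ over $\Gr(k,n)$, and the projection $q\colon I\to V_n$ is proper.
A matrix representing $C$ determines a volume form $dz/d(Cz)$ on the fiber.
It also determines the product $\delta(C\chi)\in\Lambda_n$ of the $km$ entries of $C\chi$, taken in a fixed order.
Replacing $C$ by $gC$ multiplies these by $(\det g)^{-m}$ and $(\det g)^m$, respectively.
Therefore
\[
 \Omega_\Pi=\omega_\Pi\wedge\frac{dz}{d(Cz)}\;\delta(C\chi)
\]
is a well-defined rational top form, with values in $\Lambda_n$, on the restriction $I_\Pi$ of $I$ to $\Pi$.
Let $I_{\Pi,>0}$ be the set of real points of $I$ over $\Pi_{>0}$.
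We orient it by $\omega_\Pi\wedge dz/d(Cz)$, using matrices $C$ with non-negative minors.

\begin{definition}[Positroid invariants and their chains]
Put $Y_\Pi=q(I_\Pi)$. We call $\Pi$ \emph{degenerate} if $\dim Y_\Pi<\dim I_\Pi$.
Otherwise we say that $\Pi$ \emph{lies over} $Y_\Pi$. We define
\[
 F_\Pi=q_*\Omega_\Pi\in M_{Y_\Pi},\qquad \mu_\Pi=q_*[I_{\Pi,>0}].
\]
Both are zero if $\Pi$ is degenerate. By linearity we obtain $F_\gamma\in\bigoplus_YM_Y$ and a semi-algebraic chain $\mu_\gamma$ for every $\gamma\in\Ch_d(k,n)$.
\end{definition}

The element $F_\Pi$ has degree $km$.
A non-degenerate $\Pi$ lies over $V_n$ exactly when $\dim\Pi=km$.
In that case $F_\Pi$ is a rational function, and we use the orientation $dz$ to view $\mu_\Pi$ as a function on $V_n(\R)$, defined almost everywhere.
These are the functions from the introduction.

\begin{example}
Let $m=2$, $k=1$, $n=4$. Up to overall signs, the triangle spanned by $e_1,e_2,e_3$ gives
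\[
 F_{123}=\frac{\prod_{a=1,2}\bigl(\br{23}\chi_1^a+\br{31}\chi_2^a+\br{12}\chi_3^a\bigr)}{\br{12}\br{23}\br{31}},
\]
and $\mu_{123}$ is the winding number of the triangle $z_1z_2z_3$ around the origin.
The sum $\mu_{123}+\mu_{134}$ is the winding number of the quadrilateral $z_1z_2z_3z_4$.
It does not jump when the origin crosses the diagonal $z_1z_3$.
Correspondingly, the pole $\br{13}=0$ cancels in $F_{123}+F_{134}$.
\end{example}

\begin{lemma}\label{lem:chainmap}
For $\gamma\in\Ch_d(k,n)$ we have $\sum_{Y'}\Res_{Y'}F_\gamma=F_{\partial\gamma}$ and $\partial\mu_\gamma=\mu_{\partial\gamma}$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:positroid}, the variety $I_\Pi$ is normal.
The poles of $\Omega_\Pi$ are simple, and its residues are the forms $\Omega_{\Pi'}$ of the facets.
Likewise, the boundary of $[I_{\Pi,>0}]$ is the sum of the chains $[I_{\Pi',>0}]$.
Now push forward by the proper map $q$.
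\end{proof}

Suppose that $\Pi$ has a loop or a coloop at $j$, and let $\Pi'$ be the corresponding positroid variety on $n-1$ points.
Proposition~\ref{prop:positroid} and the definitions give
\begin{equation}\label{eq:lollipop}
\begin{aligned}
 F_\Pi&=\pm F_{\Pi'},&\mu_\Pi&=\pm\mu_{\Pi'}\times\R^m&&\text{for a loop},\\
 F_\Pi&=\pm\delta(\cZ_j)F_{\Pi'},\quad&\mu_\Pi&=\pm(\sigma_j)_*\mu_{\Pi'}\times\{0\}\quad&&\text{for a coloop}.
\end{aligned}
\end{equation}
The signs depend only on $n,k,m,j$ and $\dim\Pi$.

\begin{lemma}\label{lem:sweep}
Let $Y\subset V_n$ be irreducible and $i$-stable, and let $\Pi$ be a positroid variety that is not $i$-stable.
\begin{enumerate}
\item $\Pi^+$ lies over $Y$ if and only if $\Pi$ lies over a horizontal divisor of $Y$. In this case $z_{i+1}$ does not vanish on $Y$.
\item Let $\beta\in\Ch_d(k,n)$ be a combination of cells lying over horizontal divisors of $Y$. Then $F_{\beta^+}$ decays, and the sum of its horizontal residues is $F_\beta$. The sum of the horizontal components of $\partial\mu_{\beta^+}$ is $\mu_\beta$.
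\item For such $\beta$, if $F_\beta=0$ then $F_{\beta^+}=0$, and if $\mu_\beta=0$ then $\mu_{\beta^+}=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
If a positroid variety is $i$-stable, then so is its image in $V_n$. In particular $\beta^+$ is defined. The map
\begin{equation}\label{eq:sweep}
 \A^1\times I_\Pi\to I_{\Pi^+},\qquad (u,C,z')\mapsto\bigl(Cx_i(u),\,x_i(-u)z'\bigr)
\end{equation}
is birational. So $\dim I_{\Pi^+}=\dim I_\Pi+1$, and $Y_{\Pi^+}$ is the closure of $x_i(\C)Y_\Pi$.
This proves the equivalence in~1.
If $z_{i+1}$ vanished on $Y$, the shift would act trivially and no divisor would be horizontal.

The statements about residues and boundaries in 2 follow from Lemma~\ref{lem:chainmap} and Corollary~\ref{cor:bridge}.
To see that $F_{\Pi^+}$ decays, use the coordinates of Section~\ref{sec:shifts}.
Let $s'$ be the function $s(z')$ on $I_\Pi$, so that $s=s'-u$ in \eqref{eq:sweep}.
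Since $\det x_i(u)=1$, we have
\[
 \Omega_{\Pi^+}=\frac{du}{u}\wedge\Omega_\Pi=\frac{ds}{s-s'}\wedge\Omega_\Pi.
\]
Here $\Omega_\Pi$ is written in the shift-invariant odd coordinates, and it does not depend on $s$.
The trace of this form from $\C(I_\Pi)(s)$ to $K_0(s)$ is $O(1/s)$, as claimed.

The first half of 3 now follows from \eqref{eq:liouville}.
For the second half, \eqref{eq:sweep} restricts to an orientation-preserving homeomorphism $\R_{>0}\times I_{\Pi,>0}\to I_{\Pi^+,>0}$.
Hence $\mu_{\beta^+}$ is the pushforward of $\R_{>0}\times\mu_\beta$ under $(u,z')\mapsto x_i(-u)z'$, a map that is generically finite on each $\A^1\times Y_\Pi$.
\end{proof}

\subsection{Every invariant comes from positroid cells}

\begin{proposition}\label{prop:span}
Let $Y\subset V_n$ be an irreducible subvariety.
The invariants in $M_Y$ are exactly the linear combinations of the $F_\Pi$, where $k$ is arbitrary and $\Pi\subset\Gr(k,n)$ lies over $Y$.
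\end{proposition}
\begin{proof}
We first show that every $F_\Pi$ is an invariant, by induction on $n$ and then on $\dim\Pi$.
We may assume that $n\geq1$ and that $\Pi$ is not degenerate.
If $\Pi$ has a loop or a coloop, use \eqref{eq:lollipop} and Lemma~\ref{lem:remove}.
Otherwise $n\geq2$, and Corollary~\ref{cor:bridge} gives $\Pi=\Pi_1^+$ for some $i$.
By Lemma~\ref{lem:sweep}, $F_\Pi$ decays and its only horizontal residue is $F_{\Pi_1}$.
So $F_\Pi$ is an invariant by Proposition~\ref{prop:shift}.

For the converse we use induction on $n$ and then on $\dim Y$. For $n=0$ we have $M_Y=\C$ and there is nothing to prove.
Let $n\geq 1$ and let $F\in M_Y$ be a non-zero invariant.
If some row vanishes on $Y$, or if $F$ is independent of some $z_j$, we conclude by Lemma~\ref{lem:remove} and \eqref{eq:lollipop}.
By Corollary~\ref{cor:support} we may thus assume that no row vanishes on $Y$ and that $Y$ is $i$-stable.

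The horizontal residues of $F$ are invariants with smaller support.
By induction, their sum is $F_\beta$ for a combination $\beta$ of cells lying over horizontal divisors of $Y$.
Apply Lemma~\ref{lem:sweep} for each value of $k$ that occurs in $\beta$.
It shows that the cells of $\beta^+$ lie over $Y$, and that the invariant $F-F_{\beta^+}$ has no horizontal residues.
By Proposition~\ref{prop:shift} this invariant is independent of $z_i$, and we have already treated that case.
\end{proof}

\subsection{The correspondence}

Call an open set $P\subset V_n(\R)$ \emph{$k$-large} if it meets $V_S$ for every $k$-element set $S\subset[n]$.
The whole space is $k$-large, and so is $\cP$ by Lemma~\ref{lem:ampl}.

\begin{proposition}\label{prop:kernel}
Let $\gamma\in\Ch_d(k,n)$ and let $P$ be $k$-large. Then $F_\gamma=0$ if and only if $\mu_\gamma$ vanishes on $P$.
\end{proposition}
\begin{proof}
We argue by induction on $n$ and then on $d$, for all $P$ simultaneously.
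Degenerate cells can be discarded, and both conditions can be checked on each component separately.
So we may assume that $\gamma\neq0$ and that all its cells lie over the same variety $Y$.

If $d=0$, then $\gamma$ is a non-zero multiple of one coordinate subspace, and $Y=V_S$ for a $k$-element set $S$.
In this case $F_\gamma$ is a non-zero multiple of $\prod_{j\in S}\delta(\cZ_j)$, and $\mu_\gamma$ is a non-zero multiple of $[V_S(\R)]$. Both conditions fail.
From now on $d\geq1$, so that $0<k<n$.

Suppose that $z_j$ vanishes on $Y$. Then every cell of $\gamma$ has a coloop at $j$.
The set $\sigma_j(P\cap\{z_j=0\})$ is $(k-1)$-large in $V_{n-1}(\R)$, and we conclude by \eqref{eq:lollipop} and induction.

Suppose next that no row vanishes on $Y$. Then no cell lying over $Y$ has a coloop.
By Corollary~\ref{cor:bridge}, $Y$ is $i$-stable for some $i$.
Let $\Pi$ be a cell of $\gamma$ that is not $i$-stable.
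Then $Y_{\Pi^+}=Y$, so $\Pi^+$ is degenerate, and Lemma~\ref{lem:chainmap} gives $F_{\partial\Pi^+}=0$ and $\mu_{\partial\Pi^+}=0$.
We may therefore replace $\Pi$ by $\Pi-\partial\Pi^+$.
This is a combination of $i$-stable cells, each of which is degenerate or lies over $Y$.
After these replacements, and after discarding degenerate cells, Corollary~\ref{cor:bridge} and Lemma~\ref{lem:sweep} give
\[
 \gamma=\beta^++\rho.
\]
Here the cells of $\beta\in\Ch_{d-1}(k,n)$ lie over horizontal divisors of $Y$, and those of $\rho$ have a loop at $i$.
The cells of $\partial\rho$ also have a loop at $i$, so they are $i$-stable.
Hence the horizontal residues of $F_\gamma$ add up to $F_\beta$, and the horizontal components of $\partial\mu_\gamma$ add up to $\mu_\beta$.

Assume that one of the two conditions holds for $\gamma$. Then the same condition holds for $\beta$.
By induction, applied to $P$ and to $V_n(\R)$, we get both $F_\beta=0$ and $\mu_\beta=0$.
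Lemma~\ref{lem:sweep} now shows that $F_\gamma=F_\rho$ and $\mu_\gamma=\mu_\rho$.
The image of $P$ under forgetting row $i$ is $k$-large in $V_{n-1}(\R)$.
By \eqref{eq:lollipop} and induction, the two conditions are equivalent for $\rho$.
So both hold for $\gamma$.
\end{proof}

We can now state the precise form of Theorem~\ref{thm:1}.

\begin{theorem}\label{thm:corr}
Let $Y\subset V_n$ be irreducible. Every invariant in $M_Y$ is a sum of invariants whose degrees are multiples of $m$.
Every invariant $F\in M_Y$ of degree $km$ equals $F_\gamma$ for a combination $\gamma$ of cells of $\Gr(k,n)_{\geq0}$ lying over $Y$.
The chain $\mu_F:=\mu_\gamma$ depends only on $F$, and it has the following properties.
\begin{enumerate}
\item If $\mu_F$ vanishes on some $k$-large set, then $F=0$.
\item For every prime divisor $Y'\subset Y$, the chain attached to $\Res_{Y'}F$ is the component of $\partial\mu_F$ on $Y'$.
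\end{enumerate}
\end{theorem}
\begin{proof}
Everything except 2 follows from Propositions~\ref{prop:span} and~\ref{prop:kernel}.
Let $\gamma'$ be the part of $\partial\gamma$ formed by the cells lying over $Y'$.
By Lemma~\ref{lem:chainmap} we have $\Res_{Y'}F=F_{\gamma'}$, and the component of $\partial\mu_F$ on $Y'$ is $\mu_{\gamma'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Apply Proposition~\ref{prop:span} and Theorem~\ref{thm:corr} with $Y=V_n$. Only the statement about poles needs comment.
The function $F$ has a pole along $Y'$ if and only if $\Res_{Y'}F\neq0$.
This happens if and only if $\partial\mu_F$ has a non-zero component on $Y'$, which means that $\mu_F$ jumps across an $(nm-1)$-dimensional piece of $Y'(\R)$.
The polar part $F_{\gamma'}$ is killed by the ideal of $Y'$, so the pole is simple.
\end{proof}

\section{The tree amplitude is the only local Yangian invariant}\label{sec:last}

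We now restrict the correspondence to the set $\cP$, where the chains live on the amplituhedron.
Let $k+m\leq n$. For $\gamma\in\Ch_{km}(k,n)$ define the \emph{weight}
\[
 w_\gamma(z)=\bigl(\sign\br{1\cdots m}\bigr)^k\,\mu_\gamma(z).
\]
All equalities between weights are understood almost everywhere.
By definition, $w_\gamma$ vanishes on $\cP\setminus\cA$.
An element $g\in\GL_m(\R)$ acts on $V_n(\R)$ with determinant $(\det g)^n$, and on the fibers of $I$ with determinant $(\det g)^{n-k}$.
So $\mu_\gamma(zg)=(\sign\det g)^k\mu_\gamma(z)$, and $w_\gamma$ is invariant under $\GL_m(\R)$.

\begin{definition}[Weighted tilings]
A \emph{weighted tiling} of the amplituhedron is a chain $\gamma\in\Ch_{km}(k,n)$ with $w_\gamma=1$ on $\cU$.
\end{definition}

\begin{theorem}\label{thm:unique}
Let $m\geq2$ and $k+m\leq n$.
The rational Yangian invariants of degree $km$ that are regular on the open amplituhedron $\cU$ form a space of dimension at most one.
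If this space is non-zero, then a weighted tiling exists, and the space is spanned by $F_\gamma$ for every weighted tiling $\gamma$.
For even $m$, the space contains all local invariants of degree $km$.
\end{theorem}
\begin{proof}
Let $F$ be such an invariant, and write $F=F_\alpha$ with $\alpha\in\Ch_{km}(k,n)$.
By Theorem~\ref{thm:corr}, the chain $\partial\mu_\alpha$ is supported on the poles of $F$, so it vanishes on $\cU$.
Hence $\mu_\alpha$ is locally constant on $\cU$.
The same holds for $w_\alpha$, because $\br{1\cdots m}$ has no zeros there.
The group $\GL_m(\R)$ preserves $w_\alpha$ and permutes the components of $\cU$ transitively.
So $w_\alpha$ is equal to a single constant $c$ on $\cU$.

Recall that $\cA\setminus\cU$ has smaller dimension than $\cP$, and that all weights vanish on $\cP\setminus\cA$.
If $c=0$, then $\mu_\alpha$ vanishes on the $k$-large set $\cP$, and $F=0$ by Proposition~\ref{prop:kernel}.
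The linear map $F\mapsto c$ is therefore injective.
If $c\neq0$, then $\alpha/c$ is a weighted tiling.
For any weighted tiling $\gamma$, the chain $\mu_{\alpha-c\gamma}$ vanishes on $\cP$, so $F=cF_\gamma$.
The last assertion follows from Lemma~\ref{lem:ampl}.
\end{proof}

It remains to identify the solution for $m=2$ and $m=4$.
We use the following known results.
For $m=4$ they are due to Even-Zohar, Lakrec and Tessler \cite[Theorems 1.3--1.5 and Section 8]{ELT25}, and $\cT_{n,k}$ is the set of BCFW cells.
For $m=2$ see \cite{BH19,PSW23,Lam25}.

\begin{theorem}\label{thm:tiling}
Let $m\in\{2,4\}$ and $1\leq k\leq n-m$. There is a set $\cT_{n,k}$ of $km$-dimensional positroid cells such that the following hold for every positive $Z$.
\begin{enumerate}
\item The map $C\mapsto CZ$ is injective on each cell of $\cT_{n,k}$. The images are pairwise disjoint, and their union is dense in $\cA_{n,k,m}(Z)$.
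\item At every point of the boundary of $\cA_{n,k,m}(Z)$, some physical twistor coordinate vanishes.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:orient}
The cells of $\cT_{n,k}$ can be oriented so that their sum $\tau$ is a weighted tiling.
\end{lemma}
\begin{proof}
Let $\Pi\in\cT_{n,k}$. The set $I_{\Pi,>0}\cap q^{-1}(\cP)$ is an oriented manifold of dimension $nm$, and it is the image of $B_\Pi$.
By Theorem~\ref{thm:tiling}, $q$ is injective on it.
By invariance of domain, $q$ maps it homeomorphically onto an open set $T_\Pi\subset\cP$, with locally constant local degree $\pm1$.
Together with Lemma~\ref{lem:ampl}, this shows that $w_\Pi$ is constantly $1$ or constantly $-1$ on the image of each component of $B_\Pi$.
By $\GL_m(\R)$-invariance, the sign is the same for all components.
We orient $\Pi$ so that it is positive.
On $\cP$, the weight $w_\Pi$ is then the indicator function of $T_\Pi$.
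The semi-algebraic sets $T_\Pi$ are disjoint and their union is dense in $\cA$, so $w_\tau=1$ on $\cU$.
\end{proof}

We define $R_{n,k}=F_\tau$ for $1\leq k\leq n-m$, and $R_{n,0}=1$. The following is Theorem~\ref{thm:2}.

\begin{theorem}\label{thm:final}
Let $m\in\{2,4\}$ and $n\geq m$. Then $R_{n,0},\dots,R_{n,n-m}$ form a basis of the space of local Yangian invariants on $n$ points.
\end{theorem}
\begin{proof}
The homogeneous components of a local invariant are local invariants.
A cell of dimension $km$ in $\Gr(k,n)_{\geq0}$ exists only for $k\leq n-m$.
So by Theorem~\ref{thm:1}, the degrees that can occur are $km$ with $0\leq k\leq n-m$, and in degree zero there are only constants.
Let $k\geq1$. By Theorem~\ref{thm:unique} and Lemma~\ref{lem:orient}, every local invariant of degree $km$ is a multiple of $R_{n,k}$.
Moreover $R_{n,k}\neq0$, because $\mu_\tau\neq0$.

It remains to show that $R_{n,k}$ is local.
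Let $z_0=Z_0y_0\in\cP$ be a point at which no physical minor vanishes. We claim that $\mu_\tau$ is constant near $z_0$.
If $z_0\notin\cA$, this holds because $\cA$ is closed in $\cP$.
If $z_0\in\cA$, choose a neighborhood $N_1$ of $Z_0$ and a connected neighborhood $N_2$ of $y_0$ such that no physical minor of $Zy$ vanishes on $N_1\times N_2$.
By Lemma~\ref{lem:ampl}, there is $y_1\in N_2$ with $Z_0y_1\in\cU$.
After shrinking $N_1$ we have $Zy_1\in\cU$ for all $Z\in N_1$.
The second part of Theorem~\ref{thm:tiling} now gives $Zy\in\cA$ for all $(Z,y)\in N_1\times N_2$.
So $z_0$ is an interior point of $\cA$, and $w_\tau=1$ near $z_0$.
Since $\br{1\cdots m}$ is physical, its sign is constant near $z_0$, and the claim follows.

Let $Y'$ be an irreducible hypersurface that is not the zero set of a physical minor.
By the claim, the component of $\partial\mu_\tau$ on $Y'$ vanishes on $\cP$.
By Theorem~\ref{thm:corr}, this component is the chain attached to $\Res_{Y'}R_{n,k}$.
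As $\cP$ is $k$-large, that residue is zero. So $R_{n,k}$ has no pole along $Y'$.
\end{proof}

\begin{remark}
Rationality cannot be dropped from Theorem~\ref{thm:1}, since there are algebraic and elliptic invariants \cite{ABC16,BKL21}.
We do not know whether Theorem~\ref{thm:unique} remains true for all invariants that are real analytic on $\cU$.
Such a statement would be relevant at loop level, where invariants are the homogeneous solutions of the symmetry equations \cite[\S4.2]{BBL11}.
\end{remark}

\end{document}
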